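\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{remark}
\newtheorem{defn}[Thm]{Definition}
\newtheorem{Ex}[Thm]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Reeb}{\mathsf{R}}
\newcommand{\Dot}{D_{\mathrm{ot}}}
\newcommand{\id}{\operatorname{Id}}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\Cont}{\operatorname{Cont}}

\begin{document}
\title{Positive loops, singular fillings and overtwistedness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Chantraine, Colin and Dimitroglou Rizell proved that a Liouville domain with non-zero symplectic cohomology has a strongly orderable boundary. We extend this criterion, and its Legendrian version, to finite quotients of Liouville domains. When the quotient is singular, no assumption on symplectic cohomology is needed. In the opposite direction, we prove that every closed overtwisted contact manifold, in every dimension, carries a contractible positive loop of contactomorphisms. This answers a question of Eliashberg and Polterovich, for which only one example was known.
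\end{abstract}

\maketitle

\section{Introduction}

Which contact manifolds are orderable? The question goes back to Eliashberg--Polterovich \cite{EP}. Let $(M,\xi=\ker\alpha)$ be a closed co-oriented contact manifold. An isotopy of contactomorphisms, or of Legendrians, is \emph{positive} if $\alpha$ is positive on its velocity. The manifold is \emph{orderable} if the group $\Cont_0(M,\xi)$ contains no contractible positive loop.

There is a more demanding Legendrian notion, due to Liu \cite{Liu}. Consider the contact product and its Legendrian diagonal,
$$\Pi(M)=(M\times M\times\R,\ \alpha_1-e^t\alpha_2),\qquad \Delta_M=\{(x,x,0)\}.$$
We call $M$ \emph{strongly orderable} if $\Delta_M$ lies in no contractible positive loop of Legendrians. Taking graphs shows that this implies orderability.

In this article we weaken the Floer-theoretic sufficient condition for strong orderability. We also establish that tightness is a necessary condition, already for ordinary orderability.

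\subsection{Previous results}

Our starting point is the following theorem. It strengthens a criterion of Albers--Merry \cite{AM}.

\begin{Thm}[Chantraine--Colin--Dimitroglou Rizell {\cite[Theorems 1.15 and 1.18]{CCD}}]\label{thm:ccd}\
\begin{enumerate}
\item The Legendrian boundary of an exact filling $L$ with $HW^*(L,L)\neq0$ lies in no contractible positive loop.
\item The boundary of a Liouville domain $W$ with $SH^*(W)\neq0$, for some coefficients, is strongly orderable.
\end{enumerate}
\end{Thm}

The same paper proves that hypertight manifolds are strongly orderable. Ordinary orderability has another source, namely finite symmetry. It is known for real projective spaces \cite{Giv,EP} and for lens spaces \cite{Mil,San}. Cant--Kilgore--Zhang \cite{CKZ} recently proved it for $\partial W/G$ whenever $W$ is an aspherical filling and the finite group $G$ acts freely on $\partial W$ but not on $W$.

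Much less is known in the other direction. The standard spheres of dimension at least three, and more generally the boundaries of $2$-stabilised Liouville manifolds, are non-orderable \cite{EKP}. Hedicke--Shelukhin \cite{HS} added the boundaries of subcritical Weinstein domains of dimension at least six, and $S^1\times S^2$, among other examples.

Whether overtwisted manifolds are orderable was asked in \cite[Section 1.9]{EP}. Liu \cite{Liu} showed that they are not strongly orderable, but his loops are not graphs of contactomorphisms. Casals--Presas \cite{CP} found positive loops, not known to be contractible, on certain overtwisted three-manifolds. Del Pino--Nakamura \cite{dPN} obtained energy bounds for isotopies of Legendrians that avoid an overtwisted disc. The first example was found in 2026.

\begin{Thm}[Hedicke \cite{Hed}]
The overtwisted contact structure on $S^3$ with Hopf invariant $-1$ is non-orderable.
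\end{Thm}

Its proof uses the classification of non-loose unknots. Work on further classes of examples is announced in \cite{Hed}.

\subsection{Results}

We begin with an obstruction for Legendrians which applies even when wrapped Floer cohomology vanishes, as it does for $\R^n\subset\C^n$.

\begin{Thm}\label{thm:leg}
Let $p$ be a prime and let $\Gamma=\Z/p$ act on a Liouville domain $(\overline X,\theta)$, preserving $\theta$ and freely on $\partial\overline X$. Let $\overline L\subset\overline X$ be a connected invariant exact Lagrangian filling of a Legendrian $\Lambda\neq\emptyset$, and suppose that $\overline L$ contains a fixed point. If $p$ is odd, assume that $\overline L$ has an invariant relative spin structure. Then $\Lambda/\Gamma$ lies in no contractible positive loop of Legendrians in $\partial\overline X/\Gamma$.
\end{Thm}

The last hypothesis means that $\overline L$ is oriented, and that $T\overline L\oplus V|_{\overline L}$ has an invariant spin structure for some oriented $\Gamma$-vector bundle $V$ over $\overline X$. It is automatic for a diagonal, and we obtain the following.

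\begin{Thm}\label{thm:strong}
Let a finite group $G$ act on a connected Liouville domain $W$, preserving the Liouville form and freely on $\partial W$. If $SH^*(W)\neq0$ for some coefficients, or if the action on $W$ is not free, then $\partial W/G$ is strongly orderable.
\end{Thm}

For trivial $G$ this is Theorem \ref{thm:ccd}(2). The new case is that of a singular quotient $W/G$. There it upgrades the orderability proved in \cite{CKZ} to strong orderability, for exact fillings.

\begin{Cor}\label{cor:sphere}
Let $n\ge2$ and let $G\subset U(n)$ be a finite group acting freely on $S^{2n-1}$. Then $S^{2n-1}/G$ is strongly orderable if and only if $G$ is non-trivial.
\end{Cor}

\begin{Ex}
The standard $\R P^5$ is strongly orderable, although it has no Liouville filling \cite{Zhou}. The standard $L(3,1)$ is also strongly orderable. It bounds the Stein domain obtained by attaching a handle along a stabilised unknot, and the symplectic cohomology of this domain vanishes by the surgery formula of \cite{BEE}. So the converse of Theorem \ref{thm:ccd}(2) is false; compare the question raised in \cite{Ulj}.
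\end{Ex}

Our second main result settles the overtwisted case completely.

\begin{Thm}\label{thm:ot}
Every closed connected overtwisted contact manifold, of any dimension $2n+1\ge3$, admits a contractible positive loop of contactomorphisms.
\end{Thm}

In other words, closed connected orderable contact manifolds are tight. Applying the loop to a Legendrian gives the next statement, which Liu's construction provides only in the loose case.

\begin{Cor}
In a closed connected overtwisted contact manifold, every closed Legendrian submanifold, loose or not, lies in a contractible positive loop.
\end{Cor}

As in \cite{HS}, we prove Theorem \ref{thm:ot} by shortening a Reeb flow in the contact Hofer norm. The argument there uses Legendrian skeleta of open books, and these are never loose in an overtwisted manifold. We use a generic skeleton of codimension two instead, in three steps.
\begin{itemize}
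\item Up to an arbitrarily small Hofer error, every contact isotopy can be made to avoid this skeleton. This adapts Usher's method of the rigid locus \cite{Ush}, which Rosen--Zhang \cite{RZ} brought to contact geometry.
\item The complement of the skeleton is a handlebody. With the help of an overtwisted disc, we produce arbitrarily many disjoint copies of it, with uniformly bounded conformal factors.
\item We spread the isotopy over these copies, in a variant of Sikorav's trick \cite{Sik} (see also \cite{BIP}). The contact Hofer norm is not conjugation invariant, and the trick works here because the isotopy preserves the contact form.
\end{itemize}

\subsection{A note on the hypotheses}

Theorem \ref{thm:ot} has no hypothesis beyond overtwistedness. Theorem \ref{thm:strong} needs an exact filling, whereas the weaker conclusion of \cite{CKZ} holds for aspherical ones. The two theorems show that orderability and strong orderability agree on the manifolds that they cover. We do not prove that the two notions agree in general. Nor do we decide whether boundaries of flexible Weinstein domains are non-orderable, as is expected in \cite{HS}.

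\section{Floer theory for invariant fillings}\label{sec:floer}

Here we prove Theorem \ref{thm:leg}. In place of the Borel construction used in \cite{CKZ}, we use a single count modulo $p$. Divisibility by the order of an isotropy group plays a similar role in \cite{GZ}.

\subsection{Setup}

Let $X$ and $L$ be the completions of $\overline X$ and $\overline L$. On the end $\{r\ge1\}$ we have $\theta=r\alpha$, and we write $\Reeb^t$ for the Reeb flow of $\alpha$. The fixed set of $\Gamma$ is a closed exact symplectic manifold, so it is finite. The action is free on its complement.

A Lagrangian is \emph{admissible} if it is the image of $L$ under a $\Gamma$-equivariant Hamiltonian isotopy that commutes with the Liouville flow at infinity. For an admissible $L'$ transverse to $L$ and disjoint from it at infinity, $CF(L',L)$ denotes the Floer complex over $\F_p$. Its differential counts pseudoholomorphic strips $u\colon\R\times[0,1]\to X$ with $u(s,0)\in L'$ and $u(s,1)\in L$. The input is at $s=+\infty$. All almost complex structures are invariant, and are cylindrical of contact type for large $r$.

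When $p$ is odd, signs are defined by the relative spin structure \cite[Chapter 8]{FOOO}. Since this structure is invariant, $\Gamma$ acts on the orientation lines of the generators, compatibly with the contributions of rigid strips. As $p$ is odd, it acts trivially on the line of a fixed generator.

\begin{Lem}\label{lem:count}
Let $L_\pm$ be admissible, transverse to $L$ and disjoint from it at infinity, with $L_+\cap L\subset\inte\overline X$. Suppose that there is an isotopy of admissible Lagrangians from $L_+$ to $L_-$ which is constant inside $\overline X$ and non-negative at infinity. Then, for generic invariant almost complex structures, there is a chain map
$$\Phi\colon CF(L_+,L)\to CF(L_-,L)$$
with $\langle\Phi(x),x\rangle=\pm1$ for every fixed point $x\in L_+\cap L$.
\end{Lem}

\begin{proof}
Parametrise the isotopy as $L_s$, with $L_s=L_+$ for $s\gg0$ and $L_s=L_-$ for $s\ll0$. We let $\Phi$ count rigid $J_{s,t}$-holomorphic strips with $u(s,0)\in L_s$ and $u(s,1)\in L$.

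\emph{Compactness.} Fix $r_0$ beyond which all data are cylindrical. Let $r_1>r_0$ be a regular value of $r\circ u$ and of its restriction to the boundary, and set $\Sigma=\{r\circ u\ge r_1\}$. The area of $u|_\Sigma$ is $\int_{\partial\Sigma}u^*\theta$. The part of $\partial\Sigma$ mapped to $\{r=r_1\}$ contributes non-positively, as in \cite[Lemma 7.2]{AS}. The part mapped to $L$ contributes zero. Along $\R\times\{0\}$, the integrand $\theta(\partial_su)$ is the value of $\theta$ on the velocity of $L_s$. This is non-positive, because the isotopy runs from $s=+\infty$ to $s=-\infty$. Hence $\Sigma$ is empty, and all strips stay in $\{r\le r_0\}$. Exactness now bounds their area and excludes bubbling. The same argument applies to the two differentials.

\emph{Transversality.} A non-constant strip meets the fixed set in a nowhere dense subset of its domain. For $\Phi$ the almost complex structure depends on both $s$ and $t$, so invariant perturbations near free orbits suffice to make such strips regular. For the differentials we use the regular point argument of \cite{FHS} in the quotient; see \cite[Proposition 5.13]{KS} for $p=2$. This argument applies unless $\gamma u=u(\cdot+s_0,\cdot)$ for some $\gamma\neq1$. Iterating this identity $p$ times gives $s_0=0$, so such a strip lies in the fixed set and is constant. Finally, a constant strip sits at a transverse intersection point near which the boundary conditions do not move. It is therefore regular of index zero. It follows as usual that $\Phi$ is a chain map.

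\emph{The count.} The group $\Gamma$ acts on the finite set of rigid strips from $x$ to $x$ and preserves their signs. The only invariant strip is the constant one, which contributes $\pm1$. Every other orbit has $p$ elements and contributes $0\in\F_p$.
\end{proof}

\subsection{The proof of Theorem \ref{thm:leg}}

Let $x\in\overline L$ be a fixed point.

\emph{Step 1: two push-offs.} There is an invariant Morse function on $\overline L$ which equals $r$ near $\Lambda$ and has $x$ as its only local minimum. To construct it, remove small invariant balls around the fixed points. The quotient of the remainder is a connected cobordism from the boundary component around $x$ to all the other boundary components. It thus carries a Morse function without local minima. Lift this function, and extend it with a minimum at $x$ and maxima at the other fixed points.

Extend the result to an invariant function $F_+$ on $X$ which equals $r$ near $\partial\overline X$ and on the end. Choose an invariant function $F_-$ which agrees with $F_+$ near $\overline X$, equals $-r$ at infinity, and is Morse on $L$. For small $\epsilon>0$ let $\Psi_t$ be the time-$\epsilon$ flow of $(1-t)F_++tF_-$. Then $\Psi_t|_{\overline X}$ does not depend on $t$, and $\Psi_t$ induces $\Reeb^{\epsilon(1-2t)}$ at infinity. Set $L_+=\Psi_0(L)$ and $L_-=\Psi_1(L)$.

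The generators of $CF(L_\pm,L)$ correspond to the critical points of $F_\pm|_L$, and $x$ is one of them. For small $\epsilon$ the strips have small area and stay in a Weinstein neighbourhood of $L$. Both complexes are therefore graded by the Morse index, and Floer's computation \cite{Flo} gives
$$HF^*(L_+,L)=H^*(\overline L;\F_p),\qquad HF^*(L_-,L)=H^*(\overline L,\Lambda;\F_p).$$
The first complex is spanned by $x$ in degree zero, so $x$ is a cocycle there. The second has no non-zero cocycle of degree zero, since $H^0(\overline L,\Lambda)=0$ and there are no generators of negative degree.

\emph{Step 2: the loop.} Suppose that $\Lambda/\Gamma$ lies in a contractible positive loop. Extend a contraction of this loop to ambient contact isotopies and lift them. We obtain equivariant contact isotopies $\eta^\sigma_t$ of $\partial\overline X$, for $\sigma,t\in[0,1]$, such that
$$\eta^0_t=\eta^\sigma_0=\id,\qquad \eta_1^\sigma(\Lambda)=\Lambda,$$
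and such that $t\mapsto\eta^1_t(\Lambda)$ is positive. Lift them to the end and cut off their Hamiltonians. This gives equivariant Hamiltonian isotopies $E_t^\sigma$ which are the identity on $\overline X$.

The isotopy $t\mapsto\Psi_tE^1_t(L)$ starts at $L_+$. At infinity it equals $\Reeb^{\epsilon(1-2t)}\eta_t^1(\Lambda)$, which is positive for small $\epsilon$. Continue it by $\Psi_1E_1^\sigma(L)$, with $\sigma$ decreasing from $1$ to $0$. This second isotopy is stationary at infinity and ends at $L_-$. Both isotopies are constant inside $\overline X$.

\emph{Step 3: the contradiction.} By Lemma \ref{lem:count}, $\Phi(x)$ is a cocycle of $CF(L_-,L)$ in which $x$ has a non-zero coefficient. Its component of degree zero is then a non-zero cocycle. This contradicts Step 1. \qed

\section{Shortening in the contact Hofer norm}\label{sec:hofer}

In this section $(M,\alpha)$ is any closed connected contact manifold of dimension at least three.

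\subsection{Generalities concerning the Hofer norm}

Let $\G$ be the universal cover of $\Cont_0(M,\xi)$. For an open set $U$, let $\G(U)\subset\G$ be the subgroup generated by Hamiltonians with compact support in $U$. We write $X_H$ for the contact vector field of $H$, and $\Reeb^t\in\G$ for the Reeb flow. The conformal factor of $F\in\G$ is defined by $F^*\alpha=\kappa_F\alpha$. We call $F$ \emph{strict} if $\kappa_F\equiv1$.

Shelukhin's pseudo-norm \cite{She} is
$$|g|=\inf\int_0^1\max_M|H_t|\,dt,$$
where the infimum is over the Hamiltonians of all paths representing $g\in\G$. It satisfies $|gh|\le|g|+|h|$ and $|g^{-1}|=|g|$. If $\varphi_t$ and $\psi_t$ have Hamiltonians $H_t$ and $H'_t$, then $F\varphi_tF^{-1}$ and $\varphi_t^{-1}\psi_t$ have Hamiltonians
\begin{equation}\label{eq:ham}
(\kappa_FH_t)\circ F^{-1}\qquad\text{and}\qquad \kappa_{\varphi_t}^{-1}\cdot(H'_t-H_t)\circ\varphi_t.
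\end{equation}
By the first formula, each conjugation is Lipschitz, so the pseudo-norm makes $\G$ a topological group. Conjugation by a strict element is an isometry. By the second formula, the element generated by a Hamiltonian depends continuously on that Hamiltonian in the $C^0$-norm.

\begin{Lem}[Hedicke--Shelukhin \cite{HS}]\label{lem:hs}
If $|\Reeb^T|<T$ for some $T>0$, then $M$ is non-orderable.
\end{Lem}

\begin{proof}
Represent $\Reeb^{-T}$ by a path $\varphi_t$ of length less than $T$ which is constant near its endpoints. Choose a smooth function $a$ on $\R/\Z$ with $a(t)>\max|H_t|$ and $\int_0^1a=T$, and set $A(t)=\int_0^ta$. Then $\Reeb^{A(t)}\varphi_t$ is a contractible loop. Its Hamiltonian $a(t)+H_t\circ\Reeb^{-A(t)}$ is positive.
\end{proof}

\begin{Lem}\label{lem:delete}
Let $w$ be a product, in any order, of strict elements and of arbitrary elements $k_1,\dots,k_m$. Let $s$ be the product obtained by deleting the $k_i$. Then $|s|\le|w|+\sum|k_i|$.
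\end{Lem}

\begin{proof}
Moving the strict factors to the right gives $w=k_1'\cdots k_m's$, where each $k_i'$ is the conjugate of $k_i$ by a strict element.
\end{proof}

We also need the usual fragmentation property: $\G(U\cup U')$ is generated by $\G(U)$ and $\G(U')$. To see this, let $\varphi_t$ be generated by $H_t$. Choose a cut-off function $\chi$ such that $\chi H_t$ is supported in $U$ and $(1-\chi)H_t$ in $U'$, and let $a_t$ be generated by $\chi H_t$. By \eqref{eq:ham}, $a_t^{-1}\varphi_t$ is supported in $U'$ for a short time. It remains to subdivide the time interval.

\subsection{Thin subsets}

\begin{defn}
A closed set $K\subset M$ is \emph{thin} if it is a countable union of compact sets $K_j$ with the following property. There are functions $H_1,H_2$, defined near $K_j$ and vanishing on $K_j$, such that at each point of $K_j$ at least one of the derivatives $X_{H_1}^iH_2$, $X_{H_2}^iH_1$, $i\ge1$, is non-zero.
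\end{defn}

\begin{Lem}\label{lem:generic}
Let $K$ be a closed set contained in a countable union of submanifolds of codimension at least two. Then $\psi^{-1}(K)$ is thin for a residual set of diffeomorphisms $\psi$ of $M$.
\end{Lem}

\begin{proof}
Write $K$ as a countable union of compact sets, each contained in the zero set of a locally defined submersion $h=(h_1,h_2)$ to $\R^2$. It suffices to treat one of them.

Let $d=\dim M$. Consider the $d$-jets of pairs $(H_1,H_2)$ with $X_{H_1}\neq0$ and $X_{H_1}^iH_2=0$ for $0\le i\le d$. Once the jet of $H_1$ is fixed, these are $d+1$ independent linear conditions on the jet of $H_2$. They therefore define a submanifold of codimension $d+1$ in $J^d(M,\R^2)$. Composition with $h$ is a submersion on jets. By Thom's transversality theorem, for generic $\psi$ the jet of $h\circ\psi$ misses this submanifold, and also the one obtained by exchanging the indices.

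At a common zero of $H_1=h_1\circ\psi$ and $H_2=h_2\circ\psi$, the two differentials are independent. One of them is then not a multiple of $\alpha$, and its contact vector field is non-zero. Hence one of the required derivatives is non-zero.
\end{proof}

\begin{Prop}\label{prp:dense}
If $O\subset M$ is open and $K$ is thin, then $\G(O\setminus K)$ is dense in $\G(O)$ for the pseudo-norm of $\G$.
\end{Prop}

\begin{proof}
The closure $Z$ of $\G(O\setminus K)$ in $\G$ is a subgroup. By fragmentation, there is a largest open set $\Omega\subset O$ with $\G(\Omega)\subset Z$. Set $Q=O\setminus\Omega$, so that $Q\subset K$. We must show that $Q$ is empty.

Let $H$ have compact support in $O$ and vanish on $Q$. Choose smooth functions $\rho_\delta\colon\R\to\R$ which vanish near $0$ and converge uniformly to the identity. Then $\rho_\delta\circ H$ has compact support in $\Omega$ and converges uniformly to $H$. So the flow $\varphi^t_H$ lies in $Z$. It follows that
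$$\G(\varphi_H^t(\Omega))=\varphi^t_H\,\G(\Omega)\,\varphi_H^{-t}\subset Z$$
for all $t$. By maximality, $\varphi_H^t$ preserves $\Omega$, and hence also $Q$.

Suppose that $Q\neq\emptyset$. Since $Q$ is locally compact, Baire's theorem gives a point $q\in Q$ and a neighbourhood $U\subset O$ of $q$ such that $Q\cap U\subset K_j$ for some $j$. Multiply the corresponding functions $H_1,H_2$ by a bump function with small support in $U$ which equals $1$ near $q$. They now vanish on all of $Q$. The flow line of $X_{H_1}$ through $q$ stays in $Q$, so $X_{H_1}^iH_2(q)=0$ for all $i$. In the same way $X_{H_2}^iH_1(q)=0$ for all $i$. This contradicts thinness.
\end{proof}

\subsection{Dispersible subsets}

\begin{defn}
A compact set $A\subset M$ is \emph{dispersible} if there is a constant $C$ with the following property. For every $N$ there are $F_1,\dots,F_N\in\G$ such that the sets $F_i(A)$ are pairwise disjoint and $\kappa_{F_i}\le C$ on $A$.
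\end{defn}

If some element of $\G$ maps a compact set $A$ into a dispersible set, then $A$ is dispersible.

\begin{Prop}\label{prp:short}
Let $O$ be open and $K$ thin, and assume that every compact subset of $O\setminus K$ is dispersible. Then $|g^m|/m\to0$ for every strict $g\in\G(O)$.
\end{Prop}

\begin{proof}
The limit $\nu=\lim|g^m|/m$ exists by subadditivity. Fix $\epsilon>0$. By Proposition \ref{prp:dense} there is $u=kg\in\G(O\setminus K)$ with $|k|<\epsilon$. Represent $u$ by a path supported in a compact set $A\subset O\setminus K$, and let $\ell$ be the length of this path. Let $C$ and $F_1,\dots,F_N$ be as in the definition for $A$, and set
$$w=\prod_{i=1}^NF_iuF_i^{-1}.$$
The factors have disjoint supports. Hence they commute, and $|w|\le C\ell$ by \eqref{eq:ham}. We get
$$w^m=\prod_{i=1}^NF_i(kg)^mF_i^{-1},\qquad |w^m|\le mC\ell.$$
Deleting all the factors $k$ and $F_i^{\pm1}$ leaves $g^{Nm}$. By Lemma \ref{lem:delete},
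$$|g^{Nm}|\le mC\ell+Nm\epsilon+2\sum_{i=1}^N|F_i|.$$
Divide by $Nm$ and let $m\to\infty$ to obtain $\nu\le C\ell/N+\epsilon$. Neither $C$ nor $\ell$ depends on $N$, so $\nu\le\epsilon$. Since $\epsilon$ was arbitrary, $\nu=0$.
\end{proof}

\section{Contractible positive loops in overtwisted manifolds}\label{sec:ot}

From now until the end of this section, $(M^{2n+1},\xi)$ is closed, connected and overtwisted.

\subsection{The $h$-principle}

We use the following results.

\begin{Thm}[Borman--Eliashberg--Murphy {\cite[Theorems 1.1, 1.2 and Corollary 1.4]{BEM}}]\label{thm:bem}
Let $P\subset M$ be closed, and let $\zeta$ be an almost contact structure on $M$ which is contact near $P$.
\begin{enumerate}
\item The structure $\zeta$ is homotopic, relative to $P$, to a contact structure.
\item Assume that $M\setminus P$ is connected and contains an overtwisted disc $\Dot$ for $\zeta$. Among the structures that agree with $\zeta$ near $P\cup\Dot$, the inclusion of the contact structures into the almost contact structures is a weak homotopy equivalence.
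\item Let $f$ be a codimension zero embedding of an open contact manifold into a connected overtwisted contact manifold. If $df$ is homotopic, through bundle isomorphisms, to one that preserves the almost contact structures, then $f$ is isotopic to a contact embedding.
\end{enumerate}
\end{Thm}

The space $SO(2n+1)/U(n)$ is connected and simply connected. So the hypothesis of (3) holds whenever $f$ preserves orientations and its source has the homotopy type of a graph.

\begin{Thm}[Casals--Murphy--Presas {\cite[Theorem 1.1]{CMP}}]\label{thm:cmp}
Let $\alpha_Y$ be an overtwisted contact form on a three-manifold $Y$, and let $\lambda_0=\frac12\sum(x_idy_i-y_idx_i)$. Then $(Y\times\C^{n-1},\alpha_Y+\lambda_0)$ is overtwisted.
\end{Thm}

In the next lemma it is essential that $F$ lies in the identity component. This is why we need two overtwisted discs.

\begin{Lem}\label{lem:engulf}
Let $\Dot\subset M$ be an overtwisted disc, $U\subset M\setminus\Dot$ a connected open set, and $A\subset M$ a compact set with connected complement. Let $f_t$ be a smooth isotopy of $M$ which starts at the identity and equals the identity near $\Dot$. Suppose that $A_1=f_1(A)$ lies in $U$ and that $U\setminus A_1$ is overtwisted. Then $F(A)\subset U$ for some $F\in\Cont_0(M,\xi)$.
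\end{Lem}

\begin{proof}
Let $\mathcal A$ be the space of almost contact structures that equal $\xi$ near $\Dot$, and set $\xi_t=(f_t)_*\xi$. A function $\tau\colon M\to[0,1]$ defines an element $\zeta_\tau\in\mathcal A$ by $\zeta_\tau(y)=\xi_{\tau(y)}(y)$.

Choose an overtwisted disc $\Dot'\subset U\setminus A_1$, and an open set $V\supset A_1$ whose closure lies in $U\setminus\Dot'$. Let $\chi\colon M\to[0,1]$ be supported in $V$ and equal to $1$ near $A_1$. Interpolating linearly between the functions $0$, $1$, $\chi$ and $0$ gives a loop in $\mathcal A$. This loop is contractible, because the space of functions $\tau$ is convex.

By Theorem \ref{thm:bem}(1), $\zeta_\chi$ is homotopic, relative to $A_1\cup(M\setminus V)$, to a contact structure $\eta$. Insert this homotopy and its reverse into the loop. The loop now consists of three paths:
\begin{itemize}
\item the path $\xi_t$ of contact structures from $\xi$ to $\xi_1$;
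\item a path from $\xi_1$ to $\eta$ which is constant near $A_1\cup\Dot$;
\item a path from $\eta$ to $\xi$ which is constant near $(M\setminus U)\cup\Dot'$.
\end{itemize}
Apply Theorem \ref{thm:bem}(2) to the second path with $P=A_1$ and the disc $\Dot$, and to the third with $P=M\setminus U$ and the disc $\Dot'$. This deforms them, with fixed endpoints, to paths of contact structures that are constant near the same sets. Both deformations take place in $\mathcal A$. The resulting loop of contact structures is contractible in $\mathcal A$. By Theorem \ref{thm:bem}(2) with $P=\emptyset$, it is contractible through contact structures.

By Gray's theorem, the last two paths are induced by isotopies $g_t$ and $h_t$, where $g_t$ is the identity on $A_1$ and $h_t$ is the identity outside $U$. Then $F=h_1g_1f_1$ is the endpoint of a lift of our loop under the fibration $\varphi\mapsto\varphi_*\xi$. The fibre of this fibration is the contactomorphism group. Since the loop is contractible, $F\in\Cont_0(M,\xi)$. Finally, $F(A)=h_1(A_1)\subset U$.
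\end{proof}

\subsection{A dispersible model}\label{sec:model}

Let $S$ be a compact connected planar surface. Give it a Liouville form $\lambda_S$ which equals $r^2d\phi$ near a small closed disc $D\subset\inte S$, and let $\widehat S$ be the completion. On $Y=\widehat S\times\R$ we perform a full Lutz twist of $dz+\lambda_S$. That is, we let $\alpha_Y=dz+\lambda_S$ outside $D\times\R$, and
$$\alpha_Y=a(r)\,dz+b(r)\,d\phi\quad\text{on }D\times\R.$$
Here $(a,b)=(1,r^2)$ near the centre and near the boundary of $D$, we have $ab'-a'b>0$ for $r>0$, and the curve $(a,b)$ makes one full turn around the origin. There is an overtwisted disc in $\inte D\times\{0\}$.

Equip $Y\times\C^{n-1}$ with the form $\alpha_Y+\lambda_0$, and let $\B(\rho)\subset\C^{n-1}$ be the closed ball of radius $\rho$. For $n=1$ this factor is a point. By Theorem \ref{thm:cmp}, we can fix $\rho$ so large that the interior of
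\begin{equation}\label{eq:otbox}
D\times[-\tfrac14,\tfrac14]\times\B(\rho)
\end{equation}
is overtwisted. Let $S'\subset\widehat S$ be $S$ with a closed collar attached, let $C=\max\|(a,b)\|/\min\|(a,b)\|$, and set
$$A_0=S\times[-1,1]\times\B(\rho)\ \subset\ N_0=S'\times[-3,3]\times\B(2\sqrt C\rho).$$

\begin{Lem}\label{lem:model}
For every contact embedding $\iota\colon N_0\to M$, the set $\iota(A_0)$ is dispersible.
\end{Lem}

\begin{proof}
Let $v$ be the vector field on $\widehat S$ which equals the Liouville field outside $D$ and equals $\frac{ab}{ab'-a'b}\partial_r$ on $D$. It is smooth. A direct computation shows that $z\partial_z+v$ is a contact vector field on $Y$; on $D\times\R$ the Lie derivative of $\alpha_Y$ is $\frac{ab'}{ab'-a'b}\alpha_Y$.

For $t\ge0$ the backward flow of this field has the form $(y,z)\mapsto(\sigma_t(y),e^{-t}z)$, where $\sigma_t(S)\subset S$ and $\sigma_t(D)\subset D$. Let $\kappa_t(y)$ be its conformal factor. On $D$ we have
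$$\kappa_t\cdot(a,b)=(e^{-t}a\circ\sigma_t,\ b\circ\sigma_t),$$
so $\kappa_t\le C$ there. Along any other orbit, $\kappa_t=e^{-t}\le1$ until the orbit enters $D$. Hence $\kappa_t\le C$ everywhere.

The maps
$$\Phi_t(y,z,w)=\bigl(\sigma_t(y),\ e^{-t}z,\ \sqrt{\kappa_t(y)}\,w\bigr)$$
form a contact isotopy of $Y\times\C^{n-1}$ with the same conformal factor. Given $N$, choose $t$ with $e^{-t}=1/(3N)$. For $i=1,\dots,N$, follow $\Phi_t$ by the translation $z\mapsto z+i/N$, which is strict. The $N$ images of $A_0$ are pairwise disjoint.

During these isotopies $A_0$ stays in $S\times[-1,2]\times\B(\sqrt C\rho)\subset\inte N_0$. We can therefore cut off the Hamiltonians and transport them to $M$, which gives $F_1,\dots,F_N\in\G$. The ratio of $\iota^*\alpha$ and $\alpha_Y+\lambda_0$ is bounded above and below on $N_0$. So the factors $\kappa_{F_i}$ are bounded on $\iota(A_0)$ independently of $N$.
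\end{proof}

\subsection{Strict isotopies that avoid an overtwisted ball}

By an \emph{overtwisted ball} we mean a smoothly embedded closed ball whose interior is overtwisted.

\begin{Prop}\label{prp:ball}
Let $B\subset M$ be an overtwisted ball with overtwisted complement, and let $\alpha$ be any contact form for $\xi$. Then $|g^m|/m\to0$ for every strict $g\in\G(M\setminus B)$.
\end{Prop}

\begin{proof}
\emph{Step 1: the thin set.} Choose a self-indexing Morse function $h$ on $M$ with a single local minimum and with $B=\{h\le\frac12\}$, together with a gradient vector field. Let $K$ be the set of points whose upward trajectory stays in $\{h\le2n-\frac12\}$. This set is closed. It is the union of the descending manifolds of the critical points of index at most $2n-1$, and these have codimension at least two.

By Lemma \ref{lem:generic}, we may assume that $K$ is thin after pulling back $h$ and its gradient by a diffeomorphism close to the identity. This moves $B$ slightly, which does not affect the hypotheses on $B$ and $g$. Set $O=M\setminus B$, and fix an overtwisted disc $\Dot\subset\inte B$. By Proposition \ref{prp:short}, it suffices to show that every compact set $A'\subset O\setminus K$ is dispersible.

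\emph{Step 2: embedding the model.} The set $\mathcal H=\{h\ge2n-\frac12\}\subset O$ is built from $0$-handles and $1$-handles. It is orientable. It is connected, because $M$ is obtained from it by attaching handles of index at least two. Its complement is connected as well, because $h$ has a single local minimum.

For a suitable planar surface $S$, there is thus an orientation preserving diffeomorphism $N_0\to\mathcal H$, after rounding corners. The manifold $O$ is connected and overtwisted. Apply Theorem \ref{thm:bem}(3) to an open thickening of $N_0$. We obtain a smooth isotopy with compact support in $O$ which takes this diffeomorphism to a contact embedding $\iota\colon N_0\to O$. Set $U=\iota(\inte A_0)$.

\emph{Step 3: moving into the model.} Cut off the gradient of $h$ inside $B$ so that it vanishes near $\Dot$. For large $T$, its time-$T$ flow takes $A'$ into $\mathcal H$. Let $A\supset A'$ be the preimage of $\mathcal H$ under this flow. Its complement is connected.

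Now perform three smooth isotopies in succession. The first is the flow from $A$ to $\mathcal H$. The second is the isotopy from $\mathcal H$ to $\iota(N_0)$ found in Step 2. The third is supported near $\iota(N_0)$, and shrinks this handlebody onto a small neighbourhood of a graph in $\iota((\inte S\setminus D)\times\{0\}\times\{0\})$.

All three isotopies are the identity near $\Dot$. The final image of $A$ lies in $U$ and misses the overtwisted image of \eqref{eq:otbox}. By Lemma \ref{lem:engulf}, an element of $\Cont_0(M,\xi)$ maps $A$ into $\iota(A_0)$. By Lemma \ref{lem:model}, $A'$ is dispersible.
\end{proof}

\subsection{The proof of Theorem \ref{thm:ot}}

By Theorem \ref{thm:bem}(3), the open ball $\inte D\times\R\times\C^{n-1}$ of Section \ref{sec:model} embeds into every connected overtwisted manifold of dimension $2n+1$. It contains disjoint translates of \eqref{eq:otbox}. Hence every such manifold contains two disjoint overtwisted balls. In particular, we can choose an overtwisted ball $B_1\subset M$ whose complement is overtwisted.

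Consider the tube
$$\mathcal T=\inte D\times\R/\Z\times\C^{n-1},\qquad \alpha_{\mathcal T}=a(r)\,dz+b(r)\,d\phi+\lambda_0.$$
It has the homotopy type of a circle, so Theorem \ref{thm:bem}(3) embeds it into $M\setminus B_1$. Its Reeb vector field is $(b'\partial_z-a'\partial_\phi)/(ab'-a'b)$, which preserves $r$ and $w\in\C^{n-1}$.

Choose a compactly supported function $H_1$ on $\mathcal T$ which depends only on $r$ and $w$, and which equals $1$ near an overtwisted ball $B_2\subset\mathcal T$. Extend it by zero to $M$. Choose a contact form $\alpha$ on $M$ which agrees with $\alpha_{\mathcal T}$ near the support of $H_1$. Then $H_1$ and $H_2=1-H_1$ are invariant under the Reeb flow of $\alpha$. Their flows are therefore strict and commute with each other. If $g_1,g_2\in\G$ are their time-one maps, then
$$\Reeb^m=g_1^mg_2^m,\qquad g_1\in\G(M\setminus B_1),\qquad g_2\in\G(M\setminus B_2).$$
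The balls $B_1$ and $B_2$ are disjoint, so each has an overtwisted complement. Proposition \ref{prp:ball} gives
$$\frac{|\Reeb^m|}{m}\le\frac{|g_1^m|}{m}+\frac{|g_2^m|}{m}\longrightarrow0.$$
By Lemma \ref{lem:hs}, $M$ admits a contractible positive loop. \qed

\section{Applications to strong orderability}

We deduce Theorem \ref{thm:strong} from Theorem \ref{thm:leg} by passing to the diagonal, as is done in \cite{CCD} for Theorem \ref{thm:ccd}(2).

\begin{proof}[Proof of Theorem \ref{thm:strong}]
Write $Y=\partial W$ and $M=Y/G$, and suppose that $\Delta_M$ lies in a contractible positive loop. Extend a contraction of the loop to a family of compactly supported contact isotopies of $\Pi(M)$. Lift these to the finite cover $\Pi(Y)$. The lifts commute with $G\times G$. Since the loop is contractible, they bring $\Delta_Y$ back to itself. We thus obtain a positive loop based at $\Delta_Y$, together with a contraction, through Legendrians invariant under the diagonal action of $G$. If $SH^*(W)\neq0$, this contradicts Theorem \ref{thm:ccd}(2).

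Otherwise the action is not free, and some subgroup $\Gamma\cong\Z/p$ of prime order fixes a point $x\in W$. Let $(\widehat W,\lambda)$ be the completion of $W$, and consider the Liouville manifold
$$(X,\theta)=(\widehat W\times\widehat W,\ \lambda_1-\lambda_2)$$
with the diagonal action of $\Gamma$. The fixed set is compact, so the action on the ideal contact boundary of $X$ is free. On the product of the two symplectisations we have $\theta=e^{s_1}(\alpha_1-e^{s_2-s_1}\alpha_2)$. This identifies $\Pi(Y)$ equivariantly with an open subset of the ideal boundary.

The diagonal $L\subset X$ is a connected invariant exact filling of $\Delta_Y$, and it contains the fixed point $(x,x)$. Let $V$ be the pull-back of $T\widehat W$ from the first factor, so that $TL\oplus V|_L=T\widehat W\oplus T\widehat W$. With $d=\dim W$, the diagonal homomorphism $SO(d)\to SO(2d)$ is trivial on fundamental groups, and hence lifts to $\mathrm{Spin}(2d)$. This gives a canonical, and therefore invariant, spin structure on $TL\oplus V|_L$.

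Theorem \ref{thm:leg} now applies to an invariant Liouville domain in $X$. It says that $\Delta_Y/\Gamma$ lies in no contractible positive loop, contrary to the first paragraph.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sphere}]
If $G$ is non-trivial, apply Theorem \ref{thm:strong} to the unit ball in $\C^n$, whose centre is fixed. If $G$ is trivial, the sphere is non-orderable by \cite{EKP}, and so it is not strongly orderable.
\end{proof}

\end{document}
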